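\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Circle squaring with thin boundaries]
{Circle squaring and small denominators: pieces with boundaries of the least possible dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\def\Qq{\mathbb{Q}}
\def\Rr{\mathbb{R}}
\def\Zz{\mathbb{Z}}
\def\FFF{\mathcal{F}}
\def\LLL{\mathcal{L}}
\def\RRR{\mathcal{R}}
\def\TTT{\mathcal{T}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\begin{abstract}
Let $A,B\subset\Rr^d$, $d\ge2$, be bounded Borel sets of the same positive volume, and let $s<d$ be the larger of the upper Minkowski dimensions of their boundaries. We determine how thin the boundaries of the pieces can be in an equidecomposition of $A$ and $B$.

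\textit{(i)} With rigid motions, one can use Borel pieces whose boundaries have dimension at most $s$. This is optimal. In particular, Tarski's circle squaring is possible with boundaries of dimension one, and with pieces that are finite Boolean combinations of open sets.

\textit{(ii)} With translations whose coordinates lie in $\Zz w_1+\dots+\Zz w_r$, where the $w_l$ are algebraic and linearly independent over $\Qq$ and $r$ is large, one can reach the dimension $s+\frac1{r-1}$. This value is exact for a right-angled simplex and a cube.

\textit{(iii)} For a disc and a square with translations only, the infimum of the dimension is one, and it is not attained.
\end{abstract}

\maketitle

\section*{Contents}

\noindent 1. Introduction

\noindent 2. Equidecompositions and cancellation

\noindent 3. Small denominators and short paths

\noindent 4. Main results

\noindent 5. Fragments and their boundaries

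\noindent 6. Sorting the fragments

\noindent 7. Transport along thin tubes. Proof of the Main Theorem

References

\section{Introduction}

Two sets $A,B\subset\Rr^d$ are \textit{equidecomposable} if there are finite partitions
\begin{equation}\label{dec}
A=A_1\sqcup\dots\sqcup A_p,\qquad B=g_1A_1\sqcup\dots\sqcup g_pA_p
\end{equation}
with isometries $g_i$. This paper is concerned with the size of the boundaries $\partial A_i$. We measure it by the upper Minkowski dimension
\[
\dim X=\limsup_{\delta\to0}\frac{\log N_\delta(X)}{\log(1/\delta)},
\]
where $N_\delta(X)$ is the least number of closed balls of radius $\delta$ that cover $X$. Our standing assumptions are that $d\ge2$, that $A$ and $B$ are bounded Borel sets, and that
\begin{equation}\label{hyp}
|A|=|B|>0,\qquad s=\max\{\dim\partial A,\ \dim\partial B\}<d .
\end{equation}
Here $|\cdot|$ is Lebesgue measure. Necessarily $s\ge d-1$, because the projection of $\partial A$ to a hyperplane contains that of $A$. Also $\max_i\dim\partial A_i\ge s$ in \eqref{dec}, because the boundary of a finite union lies in the union of the boundaries.

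In 1925 Tarski \cite{T} asked whether a disc and a square of the same area are equidecomposable. The main steps since then were the following.

\textit{(i)} Dubins, Hirsch and Karush \cite{DHK} showed that the disc cannot be squared with Jordan domains as pieces, even if their boundaries are ignored.

\textit{(ii)} Laczkovich \cite{L1,L2} answered Tarski's question affirmatively. He proved that \eqref{hyp} implies \eqref{dec} with translations $g_i$. Grabowski, M\'ath\'e and Pikhurko \cite{GMP} made the pieces Lebesgue measurable, and Marks and Unger \cite{MU} made them Borel.

\textit{(iii)} M\'ath\'e, Noel and Pikhurko \cite{MNP} obtained pieces with $\dim\partial A_i<d$. For the disc and the square their pieces are Boolean combinations of $F_\sigma$ sets, and
\[
\dim\partial A_i\le 1.987 .
\]

This is the best bound known to us. It leaves open where the least possible dimension lies between $1$ and $1.987$. We settle this question, and the same question for every pair satisfying \eqref{hyp}. The results are as follows; see Theorems 4.2 and 4.3.

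\textit{(i)} There is an equidecomposition by rigid motions with Borel pieces and
\begin{equation}\label{resR}
\max\nolimits_i\dim\partial A_i=s .
\end{equation}
Thus the disc can be squared with boundaries of dimension one. Likewise, a regular tetrahedron can be turned into a cube with boundaries of dimension two, although polyhedral pieces are excluded by Dehn's theorem \cite{De}.

\textit{(ii)} Let $w_1,\dots,w_r$, $r\ge2$, be positive algebraic numbers linearly independent over $\Qq$, and let $\frac1{r-1}<1-\frac sd$. There is an equidecomposition by translations with coordinates in $\Zz w_1+\dots+\Zz w_r$, with Borel pieces and
\begin{equation}\label{resT}
\max\nolimits_i\dim\partial A_i\le s+\frac1{r-1}.
\end{equation}

In both statements, if $A$ and $B$ are finite Boolean combinations of open sets, then so are the pieces.

The exponent in \eqref{resT} cannot be lowered when $A$ is a right-angled simplex and $B$ is a cube. For the disc and the square, \eqref{resR} cannot be achieved without rotations. Both facts are proved at the end of Section~4.

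The starting point is Skriganov's work \cite{Sk} on integer points in the simplex $x_l\ge0$, $w_1x_1+\dots+w_rx_r\le t$. He expands a smoothed count in a Fourier series and reduces the error to sums of the form
\begin{equation}\label{sum}
\sum_{m\le T}\frac1{m\,\langle m\theta_2\rangle\cdots\langle m\theta_r\rangle},\qquad \theta_l=\frac{w_l}{w_1},
\end{equation}
where $\langle x\rangle$ is the distance from $x$ to $\Zz$. For algebraic weights he bounds these sums by $O(T^\epsilon)$, using Schmidt's theorem and the spacing of the small denominators. In Section~3 we apply this argument to a thin layer between two parallel hyperplanes. It shows that a translation of length about $\delta$ can be composed of $\delta^{-1/(r-1)-\epsilon}$ steps $\pm w_l$. This exponent is the excess dimension in \eqref{resT}. Conversely, small denominators in the Fourier transform of a simplex show that the excess is unavoidable.

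The passage from short translations to equidecompositions has three parts. First, we cut $A$ and $B$ by finer and finer grids and cancel full cubes against each other. What is left at mesh $\delta$ fits into a cube of side about $\delta^{1-s/d}$ (Section~5). Second, we repack the remainder from one mesh to the next in logarithmically many moves, each using one translation (Section~6). Third, we break every move into steps from a fixed finite set, and route different moves through different thin tubes (Section~7). The total traffic through any point is then bounded. With rotations available, $\delta^{-o(1)}$ steps per move suffice, and this gives \eqref{resR}.

Some comments on the origin of the tools are in order. Sums like \eqref{sum}, for generic vectors, already occur in Laczkovich's proof. Niederreiter \cite{N} applied Schmidt's theorem to discrepancy, and Proposition~3.1 below could also be deduced from \cite[Theorem~4.3]{Sk} or from a transference theorem. For \eqref{resR} only its classical case $r=2$ is needed. The reduction of equidecomposability to a bounded integer flow is due to Marks and Unger \cite{MU}; we carry it out by Zylev's cancellation argument \cite{Z}. The sorting uses the network of Bene\v s \cite{Be}. Lemma~3.2 is an instance of the familiar exponential distortion of translations in solvable groups. To our knowledge, circle squaring with algebraic translations has been announced by Marks and Unger, and with pieces that are both $F_\sigma$ and $G_\delta$ by Unger, Varadarajan and Weilacher.

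No earlier circle squaring theorem is used in the proofs. We do not treat $d=1$, and we do not estimate the number of pieces.

\section{Equidecompositions and cancellation}

We write $\chi_X$ for the indicator of $X$, $\tau_v$ for the translation by $v$, and $(gf)(x)=f(g^{-1}x)$ for an isometry $g$. The standard basis of $\Rr^d$ is $e_1,\dots,e_d$.

Fix $\sigma$ with $d-1\le\sigma<d$. Let $\RRR_\sigma$ be the class of bounded Borel sets $X$ with $\dim\partial X\le\sigma$. It contains all boxes, and it is closed under isometries, finite unions, intersections and differences. Its members are Jordan measurable.

For a function $f$, let $\Sigma(f)$ be the closed set of points at which $f$ is not locally constant. Let $\FFF_\sigma$ consist of the bounded Borel functions $f:\Rr^d\to\Zz$ with bounded support and $\dim\Sigma(f)\le\sigma$. The boundary of any level set of $f$ lies in $\Sigma(f)$. Hence $\FFF_\sigma$ consists of the integer combinations of indicators of sets in $\RRR_\sigma$.

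A set is \textit{constructible} if it is a finite Boolean combination of open sets. A function in $\FFF_\sigma$ is constructible if its level sets are.

Let $\Gamma$ be a group of isometries that contains the translations by $G^d$ for some dense subgroup $G\subset\Rr$. We write $X\sim Y$ if $X$ and $Y$ are equidecomposable with pieces in $\RRR_\sigma$ and isometries in $\Gamma$. This is an equivalence relation.

\begin{definition}
A function is \textit{negligible} if it is a finite sum of terms $\psi-g\psi$ with $\psi\in\FFF_\sigma$ and $g\in\Gamma$. The equality is required at every point.
\end{definition}

\begin{lemma}[\bf The Cancellation Lemma]
Let $X,Y,C\in\RRR_\sigma$, with $|X|>0$ and $C$ disjoint from $X\cup Y$. If $X\sqcup C\sim Y\sqcup C$, then $X\sim Y$.
\end{lemma}

\begin{proof}
We can cut $C$ into small parts and cancel them one at a time. So assume that $2|C|<|X|$. Let $\varphi:X\sqcup C\to Y\sqcup C$ be the given piecewise isometry, and put $X_0=X\cap\varphi^{-1}(Y)\in\RRR_\sigma$. Then $|X_0|\ge|X|-|C|>|C|$.

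Take a grid of half-open cubes whose side is a small element of $G$. By Jordan measurability, fewer cubes meet $C$ than are contained in $X_0$. Hence $C\sim C'$ for some $C'\subset X_0$. Since $\varphi(C')\subset Y$ and $\varphi(C')\sim C$,
\[
X\sim(X\sqcup C)\setminus C'\sim(Y\sqcup C)\setminus\varphi(C')\sim Y .\qedhere
\]
\end{proof}

\begin{proposition}
Let $A,B\in\RRR_\sigma$ and $|A|>0$. If $\chi_A-\chi_B$ is negligible, then $A\sim B$. If $A$, $B$ and the functions $\psi$ involved are constructible, then so are the pieces.
\end{proposition}

\begin{proof}
Expand each $\psi$ into indicators, and note that $-(\chi_C-g\chi_C)=\chi_{gC}-g^{-1}\chi_{gC}$. This gives finitely many $C_i\in\RRR_\sigma$ and $g_i\in\Gamma$ with
\begin{equation}\label{stable}
\chi_A+\sum\nolimits_i\chi_{g_iC_i}=\chi_B+\sum\nolimits_i\chi_{C_i}.
\end{equation}
Let $C$ be the union of translates of the $C_i$ by vectors in $G^d$, chosen disjoint from each other and from $A\cup B$. Consider the atoms of the finite Boolean algebra generated by $A$, $B$, the $C_i$ and the $g_iC_i$. By \eqref{stable}, the sets $A\sqcup C$ and $B\sqcup C$ can be cut into $\Gamma$-images of atoms, with each atom used equally often on both sides. So $A\sqcup C\sim B\sqcup C$, and Lemma~2.1 applies. All the operations used preserve constructibility.
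\end{proof}

\section{Small denominators and short paths}

Let $w_1,\dots,w_r$, $r\ge2$, be positive algebraic numbers linearly independent over $\Qq$. Put
\[
G=\Zz w_1+\dots+\Zz w_r,\qquad \theta_l=w_l/w_1 .
\]
The \textit{height} of $\gamma=\sum n_lw_l\in G$ is $H(\gamma)=\sum|n_l|$. The height of $v\in G^d$ is the sum of the heights of its coordinates. Implied constants in this section depend on the weights, on $d$ and on $\epsilon$.

Schmidt's theorem \cite[Chap.~VI, Theorem~1B]{Sch} states that for every $\epsilon>0$
\begin{equation}\label{schmidt}
\langle m\theta_2\rangle\cdots\langle m\theta_r\rangle\gg m^{-1-\epsilon},\qquad m\in\Zz_{>0}.
\end{equation}
In particular, each factor is $\gg m^{-1-\epsilon}$. The next lemma and its proof follow \cite[Lemma~3.1 and Proposition~3.2]{Sk}.

\begin{lemma}
For every $\epsilon>0$,
\[
\sum_{m\ge1}\frac1{m^{1+\epsilon}\,\langle m\theta_2\rangle\cdots\langle m\theta_r\rangle}<\infty .
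\]
\end{lemma}

\begin{proof}
Let $T\ge2$. Classify the integers $1\le m\le T$ by the integers $k_l$ with $2^{-k_l-1}<\langle m\theta_l\rangle\le2^{-k_l}$, and by the side of $m\theta_l$ on which the nearest integer lies. Fix a class and put $P=2^{-k_2-\dots-k_r}$.

If $m'$ is a member of the class, or a positive difference of two members, then $\prod_l\langle m'\theta_l\rangle\le P$. By \eqref{schmidt}, $m'\gg P^{-1/(1+\epsilon)}$. So a nonempty class has $P^{-1}\ll T^{1+\epsilon}$, and it has $O(TP^{1/(1+\epsilon)})$ members. Its contribution to $\sum_{m\le T}\prod_l\langle m\theta_l\rangle^{-1}$ is $\ll TP^{-\epsilon/(1+\epsilon)}\ll T^{1+\epsilon}$.

There are $O((\log T)^{r-1})$ nonempty classes, so the last sum is $O(T^{1+2\epsilon})$. Summation over dyadic ranges proves the lemma with $3\epsilon$ in place of $\epsilon$.
\end{proof}

\begin{proposition}
Let $\epsilon>0$, $|y|\le1$ and $0<\delta\le1$. The interval $[y,y+\delta]$ contains an element $\gamma\in G$ with
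\[
H(\gamma)\ll\delta^{-\frac1{r-1}-\epsilon}.
\]
\end{proposition}

\begin{proof}
Let $\omega\ge0$ be a smooth function supported in $[0,1]$ with integral $1$. For a positive integer $q$, consider the smoothed number of integer points in a layer,
\[
M(y)=\sum_{n_1\in\Zz}\ \sum_{0\le n_2,\dots,n_r<q}\omega\Big(\frac{n_1w_1+\dots+n_rw_r-y}{\delta}\Big).
\]
Write $\widehat\omega(u)=\int\omega(x)e^{-2\pi iux}dx$. Poisson summation in $n_1$ gives
\[
M(y)=\frac{\delta}{w_1}\sum_{m\in\Zz}\widehat\omega\Big(\frac{m\delta}{w_1}\Big)e^{-2\pi imy/w_1}
\prod_{l=2}^r\ \sum_{n=0}^{q-1}e^{2\pi imn\theta_l}.
\]
For $m\ne0$ the inner sum has modulus at most $\langle m\theta_l\rangle^{-1}$. Also $|\widehat\omega(u)|\ll|u|^{-1-\epsilon}$. By Lemma~3.1,
\[
M(y)=w_1^{-1}\delta\,q^{r-1}+O(\delta^{-\epsilon}).
\]
This is positive for some $q\ll\delta^{-(1+\epsilon)/(r-1)}$. A nonzero term of $M(y)$ gives $\gamma$, and it has $|n_1|\ll q$.
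\end{proof}

A translation can be carried out along a path that seldom returns close to itself.

\begin{proposition}
Let $\epsilon>0$, $x\in\Rr^d$ and $0\ne v\in G^d$, with $x$ and $x+v$ in the unit ball. There is a path $x=x_0,x_1,\dots,x_L=x+v$ with steps of the form $\pm w_le_a$ and with $L\ll H(v)$, such that the following holds.

(i) A set of diameter at most $H(v)^{-1-\epsilon}$ contains $x_i$ for only $O(1)$ indices $i$.

(ii) The path lies on $d$ segments inside a fixed ball. Each segment is parallel to a coordinate axis, and each of its $d-1$ constant coordinates is a coordinate of $x$ or of $x+v$.
\end{proposition}

\begin{proof}
We change the coordinates one after another. Suppose that the $a$-th coordinate has to change by $\gamma=\sum n_lw_l$, where $|\gamma|\le2$. For $l=2,\dots,r$ in turn, make $|n_l|$ steps $\operatorname{sgn}(n_l)w_le_a$. After each of them, make $O(1)$ steps $\pm w_1e_a$ to bring the total change of this coordinate into $[0,w_1)$. At the end the change is congruent to $\gamma$ modulo $w_1$, and $O(1)$ further steps $\pm w_1e_a$ make it equal to $\gamma$. This proves (ii) and the bound on $L$.

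For fixed $a$ and $l$, the values of the $a$-th coordinate modulo $w_1$ run through an arithmetic progression with difference $\pm w_l$ and at most $H(v)+1$ terms. Each term occurs $O(1)$ times. By \eqref{schmidt}, distinct terms are at distance $\gg H(v)^{-1-\epsilon}$ in $\Rr/w_1\Zz$. This proves (i).
\end{proof}

Rotations give much shorter words. Let $R_a$, $1\le a\le d$, be the rotation about the origin through the angle $\phi=\arccos\frac35$ in the plane of $e_a$ and $e_{a+1}$, where $e_{d+1}=e_1$.

\begin{lemma}
Let $t\in\Rr$, $m\in\Zz_{>0}$ and $y\in5^{-m}\Zz$ with $|y|\le1$. The translation by $tye_a$ is a product of $O(m^2)$ factors $R_a^{\pm1}$ and $\tau_{\pm te_a}$. Every partial product moves the origin by $O(m|t|)$.
\end{lemma}

\begin{proof}
We have $(R_a^i+R_a^{-i})e_a=c_ie_a$ with $c_i=2\cos i\phi$. Since $c_0=2$, $c_1=\frac65$ and $c_{i+1}=\frac65c_i-c_{i-1}$, the number $5^ic_i$ is an integer congruent to $1$ modulo $5$ for $i\ge1$. Choosing digits $y_m,\dots,y_1\in\{0,\dots,4\}$ in this order, we obtain
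\[
y=y_0+\sum\nolimits_{i=1}^my_ic_i,\qquad y_0\in\Zz,\quad |y_0|\le8m+1 .
\]
So $tye_a$ is a sum of $O(m)$ vectors $\pm tR_a^ie_a$ with $|i|\le m$. The translation by such a vector is $R_a^i\tau_{\pm te_a}R_a^{-i}$. The resulting word contains $O(m)$ translations, and the other factors preserve the distance to the origin.
\end{proof}

\section{Main results}

We treat two cases at once. Each specifies a group $\Gamma$ and an exponent $\kappa$.

\textit{Case (T).} The group $G$ is as in Section~3, $\Gamma$ consists of the translations by $G^d$, and $\kappa=\frac1{r-1}$.

\textit{Case (R).} Here $G=\Zz+\Zz\sqrt2$, the group $\Gamma$ is generated by the translations by $G^d$ and by $R_1,\dots,R_d$, and $\kappa=0$.

We assume that
\begin{equation}\label{kappa}
\kappa<1-s/d ,
\end{equation}
which is automatic in Case (R). From now on $\sigma=s+\kappa$. Note that $d-1\le\sigma<d$.

\begin{theorem}[\bf The Main Theorem]
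Assume \eqref{hyp} and \eqref{kappa}. Then $\chi_A-\chi_B$ is negligible: there is a finite representation
\[
\chi_A-\chi_B=\sum\nolimits_i(\psi_i-g_i\psi_i),\qquad \psi_i\in\FFF_{s+\kappa},\quad g_i\in\Gamma .
\]
If $A$ and $B$ are constructible, the $\psi_i$ can be taken constructible.
\end{theorem}

Sections 5--7 contain the proof. We first record its consequences.

\begin{theorem}[\bf Equidecompositions with Thin Boundaries]
Assume \eqref{hyp}.

(i) The sets $A$ and $B$ are equidecomposable by orientation-preserving isometries, with Borel pieces whose boundaries have dimension at most $s$.

(ii) If $\frac1{r-1}<1-\frac sd$, they are equidecomposable by translations from $G^d$, with Borel pieces whose boundaries have dimension at most $s+\frac1{r-1}$.

If $A$ and $B$ are constructible, then the pieces can be taken constructible in both statements.
\end{theorem}

\begin{proof}
Combine Proposition~2.1 with Theorem~4.1, in Case (R) for (i) and in Case (T) for (ii).
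\end{proof}

\begin{theorem}[\bf Circle Squaring]
Let $A$ be a closed disc and $B$ a closed square of the same area.

(i) They are equidecomposable by rigid motions, with constructible pieces whose boundaries have dimension at most one.

(ii) Over all equidecompositions by translations, the infimum of $\max_i\dim\partial A_i$ equals one. It is not attained.
\end{theorem}

\begin{proof}
Apply Theorem~4.2 with $d=2$ and $s=1$. In (ii), take for $w_1,\dots,w_r$ the square roots of $r\ge4$ distinct primes, and let $r\to\infty$. The last assertion follows from Proposition~4.2 below.
\end{proof}

\textbf{Examples.}
Two examples show what is lost by using translations only. Put $D_\delta f=f-\tau_{\delta e_1}f$. The function $D_\delta\chi_X$ vanishes outside the $\delta$-neighbourhood of $\partial X$. So if $X$ is bounded and $\dim\partial X\le\beta<d$, then $X$ is measurable and, for $0<\delta\le1$,
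\begin{equation}\label{modulus}
\|D_\delta\chi_X\|_{L^1}\ll_{X,\epsilon}\delta^{d-\beta-\epsilon}.
\end{equation}
An equidecomposition by translations $v_1,\dots,v_p$ gives
\begin{equation}\label{cob}
f:=\chi_A-\chi_B=\sum\nolimits_i(\chi_{A_i}-\tau_{v_i}\chi_{A_i}).
\end{equation}
We write $\beta=\max_i\dim\partial A_i$. In both proofs we may assume $\beta<d$.

\begin{proposition}
Let $A=\{x:x_1,\dots,x_d\ge0,\ \alpha_1x_1+\dots+\alpha_dx_d\le1\}$ with all $\alpha_a>0$, and let $B$ be an axis-parallel cube of the same volume. If all $v_i$ belong to $G^d$, then
\[
\beta\ge d-1+\frac1{r-1}.
\]
Hence Theorem~4.2(ii) is exact for this pair whenever $r\ge d+2$.
\end{proposition}

\begin{proof}
Let $b$ be the side of the cube. The section of $A$ at height $x_1\in[0,1/\alpha_1]$ has volume $c(1-\alpha_1x_1)^{d-1}$ with $c>0$. Therefore, as $T\to\infty$,
\[
\widehat{\chi_A}(Te_1)=\frac{c}{2\pi iT}+O(T^{-2}),\qquad
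|\widehat{\chi_B}(Te_1)|\le\frac{b^{d-1}\langle bT\rangle}{T}.
\]
By Dirichlet's theorem, infinitely many $m\in\Zz_{>0}$ satisfy $\langle m\theta_l\rangle\le m^{-1/(r-1)}$ for all $l$. Fix a large integer $Q$. For each such $m$, choose an integer $1\le q\le Q$ so that $T=qm/w_1$ satisfies $\langle bT\rangle\le1/Q$. Then $|\widehat f(Te_1)|\gg T^{-1}$ for large $m$, and $\langle Te_1\cdot v_i\rangle\ll T^{-1/(r-1)}$.

By \eqref{modulus},
\[
|\widehat{\chi_{A_i}}(Te_1)|\le\tfrac12\|D_{1/(2T)}\chi_{A_i}\|_{L^1}\ll T^{\beta-d+\epsilon}.
\]
The Fourier transform of \eqref{cob} now gives $T^{-1}\ll T^{-1/(r-1)}T^{\beta-d+\epsilon}$ for arbitrarily large $T$.
\end{proof}

The second example quantifies the mismatch between convex and concave arcs that underlies \cite{DHK}.

\begin{proposition}
Let $A$ be a disc and $B$ a square. If $v_1,\dots,v_p$ generate a group $V$ of rank $k$, then
\[
\beta\ge1+\frac1{2k}.
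\]
\end{proposition}

\begin{proof}
Choose coordinates so that $A$ is the unit disc and $B$ is axis-parallel. Let $\delta$ be small, put $u(y)=\sqrt{1-y^2}$, and define
\begin{align*}
E&=\{x:|x_2|\le\tfrac12,\ 0\le x_1+u(x_2)\le\delta\},\\
E'&=\{x:|x_2|\le1,\ 0\le x_1-u(x_2)\le\delta\}.
\end{align*}
Then $|E|=\delta$. Almost everywhere $D_\delta f\ge\chi_E-\chi_{E'}-\chi_{E''}$, where $E''$ is a vertical strip of width $\delta$ along the left side of $B$.

For every $v=(v',v'')\in\Rr^2$ we claim that
\begin{equation}\label{tangent}
|(E+v)\cap E'|+|(E+v)\cap E''|\ll\delta^{3/2}.
\end{equation}
Horizontal sections of both intersections have length at most $\delta$. The section of the first at height $y$ is empty unless $|v'-u(y-v'')-u(y)|\le\delta$. The expression inside the modulus has second derivative at least $1$ on its interval of definition. So these $y$ form a set of measure $O(\delta^{1/2})$. The second intersection is treated in the same way, with a constant in place of $u(y)$.

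Let $\|\cdot\|$ be the word length on $V$ with respect to a basis. For $t\ge1$ put
\[
\eta(x)=\max\big\{0,\ 1-t^{-1}\min\{\|v\|:v\in V,\ x\in E+v\}\big\},
\]
where $\min\emptyset=\infty$. Then $0\le\eta\le1$ and $\eta=1$ on $E$. Moreover, $\eta$ vanishes outside $O(t^k)$ translates of $E$, and $|\eta(x+v_i)-\eta(x)|\le\|v_i\|/t$.

Take $t=c\,\delta^{-1/(2k)}$ with a small constant $c$. By \eqref{tangent}, $\int\eta\,D_\delta f\ge\delta/2$. By \eqref{cob} and \eqref{modulus},
\[
\int\eta\,D_\delta f=\sum_i\int\big(\eta(x)-\eta(x+v_i)\big)D_\delta\chi_{A_i}(x)\,dx
\ll\delta^{\frac1{2k}+2-\beta-\epsilon}.
\]
Letting $\delta\to0$ proves the claim.
\end{proof}

\section{Fragments and their boundaries}

From here on, implied constants may depend on $A$, $B$, $d$ and the weights. The symbol $o(1)$ refers to $j\to\infty$.

We fix mesh sizes $\delta_j$, $j\ge0$. In Case (T), let $\delta_j$ be an element of least height in $G\cap[5^{-j^2},2\cdot5^{-j^2}]$. By Proposition~3.1,
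\begin{equation}\label{height}
H(\delta_j)\le\delta_j^{-\kappa-o(1)}\qquad\text{in Case (T)}.
\end{equation}
In Case (R), put
\[
\delta_j=t_j5^{-j^2},\qquad t_j=(\sqrt2-1)^j\in G,
\]
and note that $H(t_j)=e^{O(j)}$. In both cases the translations by $\delta_j\Zz^d$ belong to $\Gamma$; in Case (R) this follows from Lemma~3.2. Also
\begin{equation}\label{scales}
\log(1/\delta_j)=j^2\log5+O(j+1),\qquad 2<\delta_j/\delta_{j+1}\le e^{O(j+1)}.
\end{equation}
Thus a factor $e^{O(j)}$ can always be absorbed into $\delta_j^{-o(1)}$. Put $Q_j=[0,\delta_j)^d$.

\begin{definition}
A \textit{fragment of level} $j$ is a nonempty set of the form
\[
E=(S\cap P)-x\subset Q_j ,
\]
where $S$ is $A$ or $B$, and $P\subset x+Q_j$ is a half-open axis-parallel box. The data $S$, $P$, $x$ are regarded as part of the fragment. Its \textit{sign} is $+$ if $S=A$ and $-$ if $S=B$. It is \textit{full} if $E=Q_j$.
\end{definition}

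We construct finite lists $\LLL_j$ of fragments of level $j$. To obtain $\LLL_0$, cut $A$ and $B$ by the grid $\delta_0\Zz^d$ and move the nonempty parts into $Q_0$.

Given $\LLL_j$, replace each $E\in\LLL_j$ by its \textit{children}, the nonempty sets among
\begin{equation}\label{children}
\big(E\cap(y+Q_{j+1})\big)-y,\qquad y\in\delta_{j+1}\Zz^d\cap Q_j .
\end{equation}
Such a child is a fragment of level $j+1$ with data $S$, $P\cap(x+y+Q_{j+1})$, $x+y$. Call the list of all children $\LLL'_{j+1}$. Now delete from it as many pairs as possible, each consisting of two full fragments of opposite signs. What remains is $\LLL_{j+1}$.

By induction, every list has two properties. The volumes of its fragments, taken with their signs, add up to zero. The boxes $P$ of its fragments of a given sign are pairwise disjoint.

\begin{proposition}
Let $\nu_j$ and $\nu_j'$ be the lengths of $\LLL_j$ and $\LLL_j'$. Then
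\begin{equation}\label{count}
\nu_j\le\nu_j'\le\delta_j^{-s-o(1)}.
\end{equation}
For every $\epsilon>0$, uniformly in $j\ge1$ and $0<\delta\le\delta_j$,
\begin{equation}\label{cover}
\sum\nolimits_{E\in\LLL_j'}N_\delta(\partial E)\ll_\epsilon\delta^{-s-\epsilon}.
\end{equation}
\end{proposition}

\begin{proof}
Put $K(\delta)=N_\delta(\partial A)+N_\delta(\partial B)$, so that $K(\delta)\ll_\epsilon\delta^{-s-\epsilon}$ for $\delta\le\delta_0$.

Consider a child \eqref{children} that is not full. The cube $x+y+Q_{j+1}$ either meets $\partial P$, or lies in $P$ and meets $\partial S$. There are $O((\delta_j/\delta_{j+1})^{d-1})$ cubes of the first kind for each parent. The cubes of the second kind belonging to one sign are disjoint, so their total number is $O(K(\delta_{j+1}))$.

The full fragments that survive the deletion all have the same sign. Since the signed volume is zero, they are no more numerous than the fragments that are not full. Hence
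\[
\nu_{j+1}\delta_{j+1}^{d-1}\ll\nu_j\delta_j^{d-1}+K(\delta_{j+1})\delta_{j+1}^{d-1}.
\]
We iterate this and use $s\ge d-1$ to get $\nu_j\ll_\epsilon e^{O(j)}\delta_j^{-s-\epsilon}$. As $\nu'_j\le e^{O(j)}\nu_{j-1}$, this proves \eqref{count}.

Next, $\partial(S\cap P)\subset\partial P\cup(\partial S\cap P)$. Cover this set by cubes of the grid $\delta\Zz^d$. Only $O((\delta_j/\delta)^{d-1})$ of them meet $\partial P$. The others lie in $P$ and meet $\partial S$, so they are different for different fragments of one sign. The sum in \eqref{cover} is therefore
\[
\ll\nu'_j(\delta_j/\delta)^{d-1}+K(\delta)\ll_\epsilon\delta^{-s-\epsilon}.\qedhere
\]
\end{proof}

\section{Sorting the fragments}

We pack the fragments of $\LLL_j$ tightly near the origin, and then pass from one packing to the next in few moves.

For $j\ge1$ let $m_j$ be the least integer with $2^{m_j}\delta_j\ge\delta_{j-1}$, and put $m_0=\infty$. By \eqref{scales}, $2\le m_j\ll j$ for $j\ge1$. Let $\lambda_{j,0}<\lambda_{j,1}<\dots$ enumerate the numbers
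\[
\delta_j\qquad\text{and}\qquad 2^k\delta_i\quad(0\le i\le j,\ \ 1\le k<m_i).
\]
Since $\delta_{i-1}/2\le2^{m_i-1}\delta_i<\delta_{i-1}$, consecutive terms have ratio $2$, except at $j$ places where the ratio lies in $(2,4]$. Consequently
\begin{equation}\label{lac}
\delta_j+\sum\nolimits_{k<l}\lambda_{j,k}\le\lambda_{j,l}\le2^{l+j}\delta_j .
\end{equation}
Define sets of \textit{addresses}
\[
X_j(b)=\Big\{\sum\nolimits_{l=0}^b\lambda_{j,l}\,\xi_l:\ \xi_l\in\{0,1\}^d\Big\},
\]
and let $X_j^0(b)$ be the subset where $\xi_0=0$. By \eqref{lac}, the digits identify $X_j(b)$ with $\{0,1\}^{d(b+1)}$. The cubes $z+Q_j$, $z\in X_j(b)$, are disjoint and lie in $[0,2\lambda_{j,b}]^d$.

The sequence $\lambda_{j+1,l}$ consists of $\delta_{j+1},2\delta_{j+1},\dots,2^{m_{j+1}-1}\delta_{j+1}$, followed by $\lambda_{j,1},\lambda_{j,2},\dots$. Therefore
\begin{equation}\label{refine}
X_j^0(b)+(\delta_{j+1}\Zz^d\cap Q_j)\subset X_{j+1}(b+m_{j+1}).
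\end{equation}

Let $b_j\ge0$ be the least integer with $2^{db_j}\ge\nu_j$. Give the fragments $E\in\LLL_j$ distinct addresses $z_j(E)\in X_j^0(b_j)$, and put
\[
f_j=\sum\nolimits_{E\in\LLL_j}\pm\chi_{E+z_j(E)} .
\]
Here and below each fragment is taken with its sign. The function $\chi_A-\chi_B-f_0$ is negligible, because $f_0$ arises from finitely many translations by vectors in $\delta_0\Zz^d$.

For the passage from $f_j$ to $f_{j+1}$, put
\[
b_j^*=\max\{b_j+m_{j+1},\,b_{j+1}\},\qquad Y_j=X_{j+1}(b_j^*),\qquad
\ell_j=\sqrt d\;2^{b_j^*+j+3}\delta_{j+1}.
\]
The cubes $z+Q_{j+1}$, $z\in Y_j$, lie in the closed ball of diameter $\ell_j$ centred at the origin. By \eqref{count},
\begin{equation}\label{ell}
b_j^*=O(j^2+1),\qquad \ell_j\le\delta_j^{1-s/d-o(1)}.
\end{equation}

\begin{definition}
Consider a function $\sum\pm\chi_{E+z(E)}$, where $E$ runs over part of $\LLL'_{j+1}$, $z(E)\in Y_j$, and no address is used more than three times. Its image under an isometry $g$ is called a \textit{parcel of level} $j$. The \textit{centre} of the parcel is $g(0)$. Its \textit{ball} is the closed ball of diameter $\ell_j$ with this centre.
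\end{definition}

A parcel $h$ belongs to $\FFF_\sigma$, vanishes outside its ball, and satisfies $|h|\le3$. By \eqref{cover},
\begin{equation}\label{parcel}
N_\delta(\Sigma(h))\ll_\epsilon\delta^{-s-\epsilon}\qquad\text{for }\delta\le\delta_{j+1}.
\end{equation}

A \textit{switch} in the $i$-th digit is a permutation of $\{0,1\}^L$ that preserves all other digits. The following lemma is due to Bene\v s \cite{Be}; we include its short proof.

\begin{lemma}[\bf The Switching Lemma]
Every permutation $\pi$ of $\{0,1\}^L$ is a product of $2L-1$ switches, in the digits $L,L-1,\dots,1,\dots,L-1,L$.
\end{lemma}

\begin{proof}
The case $L=1$ is clear. In general, join $\xi$ to $\xi'$ if they differ only in the last digit, and also if $\pi\xi$ and $\pi\xi'$ do. This graph is a union of two perfect matchings, so it has a proper colouring $c$ with values in $\{0,1\}$.

Let $\alpha$ replace the last digit of $\xi$ by $c(\xi)$, and let $\alpha'$ replace it by $c(\pi^{-1}\xi)$. Both are switches, and $\alpha'\pi\alpha^{-1}$ preserves the last digit. Apply the induction hypothesis to its restrictions to the two halves simultaneously.
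\end{proof}

A \textit{move of level} $j$ replaces a function $u+h$ by $u+gh$, where $u$ and $h$ are parcels of level $j$ and $g\in\Gamma$. It changes the function by a negligible one.

\begin{proposition}
One can pass from $f_j$ to $f_{j+1}$ by finitely many moves of level $j$. There is $c>0$ such that for all large $j$ this can be done with the following properties.

(i) The number of moves is $O(j^6)$.

(ii) In each move, $g$ is a translation by a vector of $G^d$ of height at most $\delta_j^{-\kappa-o(1)}$, or, in Case (R) only, one of the rotations $R_a^{\pm1}$.

(iii) The balls of $u$, $h$ and $gh$ lie within distance $e^{-cj}$ of the origin.
\end{proposition}

\begin{proof}
By \eqref{refine}, $f_j$ is the signed sum of the fragments of $\LLL'_{j+1}$ placed at distinct addresses in $Y_j$. We give them new addresses. A surviving fragment $E$ receives $z_{j+1}(E)$. The two members of each deleted pair receive a common address that is not otherwise used. There is room for this, because $\nu'_{j+1}\le\#Y_j$. With the new addresses, the signed sum is exactly $f_{j+1}$.

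For the fragments of one sign, the change of addresses is injective. So it extends to a permutation of $Y_j$, which by Lemma~6.1 is a product of $O(b_j^*)$ switches. A switch translates some fragments by a vector $\lambda e_a$, where $\lambda=\lambda_{j+1,l}$ with $l\le b_j^*$, and some others by $-\lambda e_a$. We perform it as two moves. We treat the positive fragments first and the negative ones afterwards. At no time does an address carry more than three fragments. This proves the first assertion.

Now let $j$ be large. We have made $O(j^2)$ moves, with $u$ and $h$ centred at the origin. Each is a translation by $\pm\lambda e_a$ with
\[
\lambda=2^k\delta_i\le\ell_j,\qquad i\le j+1,\qquad 0\le k<m_i .
\]
By \eqref{scales} and \eqref{ell}, this forces $i\gg j$. In particular $2^k=e^{O(j)}$. In Case (T), the proposition now follows from \eqref{height} and \eqref{ell}.

In Case (R) we have $\lambda=t_iy$ with $y=2^k5^{-i^2}$. Here $y<1$, because $\lambda<\delta_{i-1}$ and $i\ge2$. Lemma~3.2, with $m=i^2$, replaces the move by $O(j^4)$ moves of the same parcel, while $u$ stays fixed. They use the rotations $R_a^{\pm1}$ and the translations by $\pm t_ie_a$, which have height $e^{O(j)}=\delta_j^{-o(1)}$. The centre stays within $O(j^2t_i)$ of the origin. Since $i\gg j$, this gives (iii).
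\end{proof}

\section{Transport along thin tubes. Proof of the Main Theorem}

Number the moves of all sufficiently large levels consecutively by $n=1,2,\dots$. The $n$-th move has level $j=j(n)$ and has the form
\[
F_n=u_n+h_n,\qquad F_{n+1}=u_n+g_nh_n .
\]
Here $j(n)\to\infty$ and $n\ll j^7$. Each function $\chi_A-\chi_B-F_n$ is negligible.

These moves cannot simply be added up. They use infinitely many elements of $\Gamma$, and they all take place near the origin. We therefore perform each move at its own location, and resolve it into steps from the finite set
\[
\TTT=\{\tau_{\pm w_le_a}\}\quad\text{in Case (T)},\qquad
\TTT=\{\tau_{\pm e_a},\ \tau_{\pm\sqrt2e_a},\ R_a^{\pm1}\}\quad\text{in Case (R)}.
\]

Put $\rho_n=\exp(-(\log n)^2)$. By Proposition~3.1, choose $\gamma_n\in5G$ with $|\gamma_n-\rho_n|\le\rho_n^2$ and $H(\gamma_n)\ll\rho_n^{-3}$. The location of the $n$-th move is
\[
p_n=(\gamma_n,\dots,\gamma_n).
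\]
The coordinates of $R_a^{\pm1}p_n$ belong to $\{\gamma_n,-\frac15\gamma_n,\frac75\gamma_n\}\subset G$. Since $\log n=O(\log j)$, for large $n$ we have
\begin{equation}\label{slow}
H(p_n)+H(p_{n+1})\le\delta_j^{-o(1)},\qquad e^{-cj}\le\rho_n^2 .
\end{equation}

Let $I_n\subset\Rr$ be the union of the four closed intervals of radius $10\rho_n^2$ centred at
\[
\rho_n,\qquad \rho_{n+1},\qquad -\tfrac15\rho_n,\qquad \tfrac75\rho_n .
\]
Define a system of tubes
\[
U_n=\{x\in\Rr^d:\ \text{at least $d-1$ coordinates of $x$ lie in }I_n\}.
\]
Let $Z$ be the union of the coordinate axes.

\begin{lemma}
If $n_0$ is large, every point belongs to at most $4d$ of the sets $U_n$, $n\ge n_0$. For these $n$, the set $U_n$ lies within $O(\rho_n)$ of $Z$, and $U_n\cap Z$ lies within $O(\rho_n)$ of the origin.
\end{lemma}

\begin{proof}
We have $\rho_n-\rho_{n+1}\gg\rho_n/n$, which is much larger than $\rho_n^2$. So for $n\ge n_0$, each of the four families of intervals is pairwise disjoint, and a real number lies in at most four sets $I_n$. As $d\ge2$, a point of $U_n$ has at least one coordinate in $I_n$. This gives the first claim. The other two follow from $I_n\subset[-2\rho_n,2\rho_n]\setminus\{0\}$.
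\end{proof}

\begin{proposition}
For all large $n$,
\begin{equation}\label{step}
\tau_{p_n}F_n-\tau_{p_{n+1}}F_{n+1}=\sum\nolimits_{g\in\TTT}(\psi_{g,n}-g\psi_{g,n}),
\end{equation}
where each $\psi_{g,n}$ is a sum of at most $\delta_j^{-\kappa-o(1)}$ parcels of level $j=j(n)$. These parcels have the following properties, uniformly in $n$.

(i) Every point lies in $O(1)$ of their balls.

(ii) Their centres lie on $O(1)$ segments inside a fixed ball.

(iii) Their balls lie in $U_n$.
\end{proposition}

\begin{proof}
The left side of \eqref{step} equals
\[
(\tau_{p_n}u_n-\tau_{p_{n+1}}u_n)+(\tau_{p_n}h_n-\tau_{p_{n+1}}g_nh_n).
\]
If $g_n$ is a rotation $R$, we use $R\tau_{p_n}=\tau_{Rp_n}R$ to write the second bracket as
\[
(\tau_{p_n}h_n-R\,\tau_{p_n}h_n)+(\tau_{Rp_n}Rh_n-\tau_{p_{n+1}}Rh_n).
\]
The first term here already has the required form. It involves a single parcel, whose ball lies in $U_n$.

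In either case two terms remain. Each has the form $h-\tau_vh$, where $h$ is a parcel with some centre $x$, and $v\in G^d$. We may assume $v\ne0$. By Proposition~6.1 and \eqref{slow}, $H(v)\le\delta_j^{-\kappa-o(1)}$. Moreover, every coordinate of $x$ and of $x+v$ lies within $3\rho_n^2$ of one of the four points used to define $I_n$.

Take the path from $x$ to $x+v$ given by Proposition~3.2, and put $h^{(i)}=\tau_{x_i-x}h$. Then
\[
h-\tau_vh=\sum\nolimits_{i<L}\big(h^{(i)}-\tau_{x_{i+1}-x_i}h^{(i)}\big),\qquad L\ll H(v).
\]
Collecting equal steps gives \eqref{step} and the bound on the number of parcels. Proposition~3.2(ii) gives (ii). It also gives (iii), because the balls have radius $\ell_j/2\le\rho_n^2$.

By \eqref{kappa} and \eqref{ell}, there is a fixed $\epsilon>0$ such that $\ell_j\le H(v)^{-1-\epsilon}$ for all large $n$. The centres of the balls that contain a given point form a set of diameter at most $\ell_j$. So (i) follows from Proposition~3.2(i).
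\end{proof}

Fix a large $n_0$ and put
\[
\psi_g=\sum\nolimits_{n\ge n_0}\psi_{g,n},\qquad g\in\TTT .
\]
By Lemma~7.1 and Proposition~7.1, the sum has at most $4d$ nonzero terms at each point, and the terms are uniformly bounded. Thus $\psi_g$ is a bounded integer-valued Borel function with bounded support.

\begin{proposition}
We have $\dim\Sigma(\psi_g)\le s+\kappa$. If $A$ and $B$ are constructible, then so is $\psi_g$.
\end{proposition}

\begin{proof}
Let $0<\epsilon<d-s-\kappa$. We first show that, uniformly in $n\ge n_0$ and $0<\delta<1$,
\begin{equation}\label{one}
N_\delta(\Sigma(\psi_{g,n}))\ll_\epsilon\delta^{-s-\kappa-2\epsilon}.
\end{equation}
There are three ranges of $\delta$.

If $\delta\le\delta_{j+1}$, apply \eqref{parcel} to each parcel. The number of parcels is $\ll\delta_j^{-\kappa-\epsilon}\le\delta^{-\kappa-\epsilon}$.

If $\delta_{j+1}<\delta\le\ell_j$, cover the balls of the parcels entirely. By \eqref{ell} and \eqref{scales}, the number of $\delta$-balls needed is
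\[
\ll\delta_j^{-\kappa-o(1)}(\ell_j/\delta)^d\ll\delta_{j+1}^{\,d-s-\kappa-\epsilon}\,\delta^{-d}\le\delta^{-s-\kappa-\epsilon}.
\]

If $\delta>\ell_j$, then by Proposition~7.1(ii) the balls of the parcels can be covered by $O(\delta^{-1})$ balls of radius $\delta$. This suffices, since $s\ge1$. So \eqref{one} holds.

At most $\exp\sqrt{\log(1/\delta)}\ll\delta^{-\epsilon}$ indices $n$ have $\rho_n>\delta$. By Lemma~7.1, all the other $\psi_{g,n}$ vanish outside one closed $O(\delta)$-neighbourhood of a bounded part of $Z$. Therefore
\[
N_\delta(\Sigma(\psi_g))\ll_\epsilon\delta^{-s-\kappa-3\epsilon}+\delta^{-1},
\]
which proves the first assertion.

Suppose that $A$ and $B$ are constructible. By inclusion and exclusion, the indicator of a constructible set is a finite signed sum of indicators of closed sets. Applying this to $A$, $B$ and half-open boxes, we write the indicator of every fragment as a signed sum of $O(1)$ indicators of closed subsets of its closed cube.

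Substitute these sums into all the parcels. We obtain $\psi_g=\psi^+-\psi^-$, where $\psi^\pm$ are sums of indicators of closed sets. Each $n$ contributes finitely many of these sets, and they lie in $U_n$. The closed cubes within one parcel have bounded overlap. So $\psi^\pm$ are bounded, by Proposition~7.1(i) and Lemma~7.1.

By Lemma~7.1, the sums $\psi^\pm$ are locally finite when restricted to each of the three constructible sets
\[
\Rr^d\setminus Z,\qquad Z\setminus\{0\},\qquad\{0\}.
\]
Hence each set $\{\psi^\pm\ge m\}$ meets each of the three in a relatively closed subset. As $\psi^\pm$ take finitely many values, the level sets of $\psi_g$ are constructible.
\end{proof}

\begin{proof}[\bf Proof of Theorem~4.1]
The function $\tau_{p_n}F_n$ vanishes outside $U_n$. By Lemma~7.1, its value at any given point is zero for all large $n$. Summing \eqref{step} over $n\ge n_0$, we obtain at every point
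\[
\tau_{p_{n_0}}F_{n_0}=\sum\nolimits_{g\in\TTT}(\psi_g-g\psi_g).
\]
By Proposition~7.2, $\psi_g\in\FFF_{s+\kappa}$, so this function is negligible.

The difference $\chi_A-\chi_B-\tau_{p_{n_0}}F_{n_0}$ is a finite sum of terms $h-gh$, where $g\in\Gamma$ and $h$ is a finite signed sum of indicators of isometric copies of fragments. It is therefore negligible too. If $A$ and $B$ are constructible, then so are these functions $h$ and, by Proposition~7.2, the functions $\psi_g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} V.~E. Bene\v s, \textit{Mathematical Theory of Connecting Networks and Telephone Traffic}, Academic Press, New York, 1965.

\bibitem{De} M. Dehn, \textit{Ueber den Rauminhalt}, Math. Ann. \textbf{55} (1901), 465--478.

\bibitem{DHK} L. Dubins, M.~W. Hirsch, J. Karush, \textit{Scissor congruence}, Israel J. Math. \textbf{1} (1963), 239--247.

\bibitem{GMP} \L. Grabowski, A. M\'ath\'e, O. Pikhurko, \textit{Measurable circle squaring}, Ann. of Math. (2) \textbf{185} (2017), 671--710.

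\bibitem{L1} M. Laczkovich, \textit{Equidecomposability and discrepancy; a solution of Tarski's circle-squaring problem}, J. Reine Angew. Math. \textbf{404} (1990), 77--117.

\bibitem{L2} M. Laczkovich, \textit{Decomposition of sets with small boundary}, J. London Math. Soc. (2) \textbf{46} (1992), 58--64.

\bibitem{MU} A.~S. Marks, S.~T. Unger, \textit{Borel circle squaring}, Ann. of Math. (2) \textbf{186} (2017), 581--605.

\bibitem{MNP} A. M\'ath\'e, J.~A. Noel, O. Pikhurko, \textit{Circle squaring with pieces of small boundary and low Borel complexity}, arXiv:2202.01412.

\bibitem{N} H. Niederreiter, \textit{Methods for estimating discrepancy}, in: Applications of Number Theory to Numerical Analysis, Academic Press, New York, 1972, 203--236.

\bibitem{Sch} W.~M. Schmidt, \textit{Diophantine Approximation}, Lecture Notes in Math. \textbf{785}, Springer, Berlin, 1980.

\bibitem{Sk} M.~M. Skriganov, \textit{Integer points in a simplex and related Diophantine problems: Hardy--Littlewood asymptotics in higher dimensions}, arXiv:2605.14446.

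\bibitem{T} A. Tarski, \textit{Probl\`eme 38}, Fund. Math. \textbf{7} (1925), 381.

\bibitem{Z} V.~B. Zylev, \textit{Equicomposability of equicomplementable polyhedra}, Dokl. Akad. Nauk SSSR \textbf{161} (1965), 515--516.

\end{thebibliography}

\end{document}
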